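\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}

\title{Transcendence of some growth rates and spectral radii\\ of right-angled Artin groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Hyperbolic and virtually abelian groups have rational growth series for every finite generating set, and right-angled Artin groups have rational growth series for the standard one. We show that the right-angled Artin group $(F_2\times\Z)*F_4$ has a generating set whose growth series is algebraic and irrational, and another whose exponential growth rate is transcendental. So the growth series of an automatic or CAT(0) group need not be rational, nor its growth rate algebraic. We also show that simple random walk on $\langle a,b,c\mid ab=ba\rangle$ has transcendental spectral radius. Both transcendence proofs use the Hadamard square $\sum\binom{2n}{n}^2w^{2n}$, in the way that Monsky used it for Hilbert-Kunz multiplicities.
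\end{abstract}

\section{The power series $f_h$}

We begin with notation and the results that lead to our problem. Generating sets are finite and closed under inversion, and $F_m$ is the free group of rank $m$. If $S$ generates $\Gamma$, the growth series is $f_S=\sum_{\gamma\in\Gamma}t^{|\gamma|_S}$, where $|\gamma|_S$ is word length. The growth rate $\omega_S$ is the reciprocal of the radius of convergence of $f_S$. The coefficients of $f_S$ are submultiplicative, so the $n$th is at least $\omega_S^n$. Hence, for infinite $\Gamma$, $f_S(t)\to\infty$ as $t$ increases to $1/\omega_S$. For a survey of problems about these invariants see \cite{GH}.

The series $f_S$ is rational for every $S$ when $\Gamma$ is hyperbolic (by Cannon's method \cite{Ca}), virtually abelian \cite{Be}, or the Heisenberg group \cite{DS}. It is rational for a right-angled Artin group with its standard generators \cite{Chi}. In the other direction, Parry \cite{Pa} found irrational algebraic growth series, for wreath products that are not finitely presented. Stoll \cite{St} found transcendental ones for the higher Heisenberg groups, which have growth rate $1$ and are neither automatic nor CAT(0). Finitely generated groups have uncountably many growth rates \cite{Er}. Bodart \cite{Bo} obtained a finitely presented group with transcendental spectral radius by a computability argument. That argument can be adapted to growth rates using \cite{Sa}, but it needs a group with unsolvable word problem.

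As far as we know, two questions have remained open. If $\Gamma$ is automatic or CAT(0), must $f_S$ be rational, or at least $\omega_S$ algebraic, for every $S$? And can a finitely presented group have an irrational algebraic growth series? Corollary \ref{cor:alg} and Theorem \ref{thm:main} answer both. The plan comes from Monsky \cite{Mo}: make the invariant depend on one value of a Hadamard product of algebraic series, and then apply Schneider's theorem on periods. Our task is to put such a product into a growth series.

Throughout, $F$ is the free group on $a,b$, the \emph{letters} are $a^{\pm1},b^{\pm1}$, and $|x|$ is the length of $x\in F$. We put $\sigma=\sum_{x\in F}t^{|x|}=(1+t)/(1-3t)$.

Fix a group $A$ with generating set $T\not\ni1$, word length $D$ and growth series $B$. We assume that $A$ contains $F\times\langle z\rangle$, with $z$ of infinite order, and that:
\begin{enumerate}
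\item[(i)] $sz^e\in T$ whenever $s$ is a letter and $e\in\{-1,0,1\}$;
\item[(ii)] $D(xz^n)=|x|$ whenever $x\in F$ and $|n|\le|x|$;
\item[(iii)] $B$ is rational.
\end{enumerate}
The basic example is $A=F\times\langle z\rangle$, with $T$ made up of $z^{\pm1}$ and the $12$ elements in (i). Here $D(xz^n)=\max(|x|,|n|)$, and
\[
B=(1-t)\sum_{n\ge0}(2\cdot3^n-1)(2n+1)t^n.
\]

More generally, let $A$ be any right-angled Artin group whose graph is not a disjoint union of complete graphs. It has standard generators $a,b,z$ such that $z$ commutes with $a$ and $b$, while $a$ and $b$ do not commute. Let $T$ consist of the non-empty products $g_1^{\pm1}\cdots g_k^{\pm1}$ of distinct, pairwise commuting standard generators. Then (i) is clear. The retraction $A\to F$ sends each element of $T$ to a letter or to $1$, which gives (ii). Normal cube paths \cite{NR} form a regular language of $T$-geodesics with one word for each element, which gives (iii).

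\begin{definition}
Let $u_0,\dots,u_4$ be a basis of $F_5$. An \emph{arrow} is an element $[i,g,j]=u_i^{-1}gu_j$ of $A*F_5$, where $g\in A$ and $0\le i,j\le4$. It is \emph{trivial} if $i=j$ and $g=1$. $\Gamma$ is the subgroup generated by the arrows.
\end{definition}

The conjugate $u_0\Gamma u_0^{-1}$ is generated by $A$ and the four elements $u_iu_0^{-1}$ with $i\ne0$. These four, with $u_0$, are a basis of $F_5$. So $\Gamma\cong A*F_4$. Note that $[i,g,j][j,g',k]=[i,gg',k]$.

\begin{definition}
Let $h=(h_1,h_2,h_3)$ be a triple of homomorphisms $F\to\Z$ taking the letters into $\{-1,0,1\}$. Then $S_h$ consists of:
\begin{enumerate}
\item[(a)] the $[l,sz^{h_l(s)},l]$, where $l\in\{1,2,3\}$ and $s$ is a letter;
\item[(b)] the $[4,g,4]$, where $g\in T$;
\item[(c)] the \emph{switches} $[l,1,j]$ and $[j,1,l]$, where $l\in\{1,2,3\}$ and $j\in\{0,4\}$.
\end{enumerate}
$f_h$ and $\omega_h$ are the growth series and growth rate of $\Gamma$ with respect to $S_h$.
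\end{definition}

The set $S_h$ is closed under inversion, and (b) and (c) already generate $\Gamma$. In the basic example $S_h$ has $38$ elements.

A \emph{path} from $i_0$ to $i_n$ is a word in $S_h$ of the form
\[
[i_0,g_1,i_1][i_1,g_2,i_2]\cdots[i_{n-1},g_n,i_n].
\]
Its \emph{value} is $g_1\cdots g_n$. The empty word is a path from each index to itself. Let $d_{ij}(g)$ be the least length of a path from $i$ to $j$ with value $g$. Let $P$ be the $5\times5$ matrix with entries $P_{ij}=\sum_{g\in A}t^{d_{ij}(g)}$. Since $P$ is the identity matrix mod $t$, it is invertible over $\Z[[t]]$. We write $\mathbf1$ for the column vector whose five entries are $1$.

\begin{lemma}\label{lem:matrix}
$1/f_h=\mathbf1^{\mathsf T}P^{-1}\mathbf1-4$.
\end{lemma}

\begin{proof}
We use the normal form for the universal group of a groupoid \cite{Hi}, which is easy to check here. Call a product of arrows \emph{reduced} if no factor is trivial and the last index of each factor differs from the first index of the next. Merging factors and deleting trivial ones turns any product into a reduced one. Written out, a reduced product is
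\[
u_{i_1}^{-1}g_1u_{j_1}\,u_{i_2}^{-1}g_2u_{j_2}\cdots u_{i_k}^{-1}g_ku_{j_k},
\]
and nothing cancels once the $g$'s equal to $1$ are omitted. So the factors can be read off from the normal form in $A*F_5$. Thus each $\gamma\in\Gamma$ is a reduced product in just one way.

The length of $\gamma$ is the sum of the $d_{ij}(g)$ over its factors $[i,g,j]$. Concatenating shortest paths shows that it is no larger. Conversely, cut a shortest word for $\gamma$ into maximal paths. None of them multiplies out to a trivial arrow, for it could then be deleted. So they multiply out to the factors of $\gamma$, giving the other inequality.

Let $Y_i$ be the sum of $t^{|\gamma|}$ over the $\gamma\ne1$ whose first factor has first index $i$. Removing that factor, we find that $Y_i=\sum_j(P_{ij}-\delta_{ij})(f_h-Y_j)$. In vector form this says $PY=f_h(P\mathbf1-\mathbf1)$, so $Y=f_h(\mathbf1-P^{-1}\mathbf1)$. Summing the entries gives $f_h-1=f_h(5-\mathbf1^{\mathsf T}P^{-1}\mathbf1)$, which is the lemma.
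\end{proof}

Set $c_0=2$, $c_1=c_2=c_3=1$ and $c_4=0$.

\begin{lemma}\label{lem:dist}
$d_{ij}(g)=D(g)+c_i+c_j$, with the following exceptions. If $g=xz^{h_l(x)}$, where $x\in F$ and $l\in\{1,2,3\}$, then
\[
d_{ll}(g)=|x|,\qquad d_{0l}(g)=d_{l0}(g)=|x|+1,\qquad d_{00}(g)=|x|+2\ \text{ if } g\ne1.
\]
Finally $d_{00}(1)=0$.
\end{lemma}

\begin{proof}
We can go from $i$ to $4$ by $c_i$ switches, spell $g$ with $D(g)$ generators of type (b), and go to $j$ by $c_j$ switches. So $d_{ij}(g)\le D(g)+c_i+c_j$.

By (i), a path with value $g$ has at least $D(g)$ terms that are not switches. A shorter path than the one above therefore has fewer than $c_i+c_j$ switches. Each switch changes $c$ by $\pm1$. So such a path never visits the index $4$, and by parity it has at most $c_i+c_j-2$ switches. Its sequence of indices, with consecutive repetitions suppressed, must then be one of
\[
(l),\qquad(0,l),\qquad(l,0),\qquad(0,l,0),\qquad(0),
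\]
with $l\in\{1,2,3\}$. In the last case the path is empty. In the others, every term that is not a switch has type (a) and index $l$. So $g=xz^{h_l(x)}$ for some $x\in F$, and there are at least $|x|$ such terms. Spelling the reduced word for $x$ attains this bound.
\end{proof}

\begin{definition}
$v(x)$ is the number of distinct integers among $h_1(x)$, $h_2(x)$, $h_3(x)$, and $C_h=\sum_{x\in F}(3-v(x))\,t^{|x|}$.
\end{definition}

\begin{theorem}\label{thm:formula}
\begin{equation}\label{eq:f}
\frac1{f_h}=\frac1B-4+\frac{3(1-t)(1-3t)}{(1+t)^2}+\frac{(1-t)(1-2t)^2}{(1+t)(1-t^2C_h)}.
\end{equation}
\end{theorem}

\begin{proof}
Since $|h_l(x)|\le|x|$, (ii) shows that $D(xz^{h_l(x)})=|x|$. So each exception in Lemma \ref{lem:dist} lowers the distance by $2$, except that $d_{00}(1)$ is lowered by $4$. For a given $x$ there are $v(x)$ elements of the form $xz^{h_l(x)}$. Consequently
\begin{align*}
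P_{ll}&=t^2B+(1-t^2)\sigma,\\
P_{0l}=P_{l0}&=t^3B+(1-t^2)t\sigma,\\
P_{00}&=t^4B+(1-t^2)\bigl(1+t^2(3\sigma-C_h)\bigr),
\end{align*}
and the remaining entries are $P_{ij}=t^{c_i+c_j}B$.

Let $\varepsilon_0,\dots,\varepsilon_4$ be the standard column vectors. Put $p=\sum t^{c_i}\varepsilon_i$ and $q_l=\varepsilon_l+t\varepsilon_0$. The formulas above say that
\[
P=B\,pp^{\mathsf T}+(1-t^2)\sigma\sum_{l=1}^3q_lq_l^{\mathsf T}+(1-t^2)(1-t^2C_h)\,\varepsilon_0\varepsilon_0^{\mathsf T}.
\]
Now $p,q_1,q_2,q_3,\varepsilon_0$ is a basis of $\Z[t]^5$, and
\[
\mathbf1=p+(1-t)(q_1+q_2+q_3)+(1-t)(1-2t)\varepsilon_0.
\]
It follows that
\[
\mathbf1^{\mathsf T}P^{-1}\mathbf1=\frac1B+\frac{3(1-t)^2}{(1-t^2)\sigma}+\frac{(1-t)^2(1-2t)^2}{(1-t^2)(1-t^2C_h)}.
\]
Substitute the value of $\sigma$ and apply Lemma \ref{lem:matrix}.
\end{proof}

Theorem \ref{thm:formula} shows that $f_h$ and $C_h$ generate the same field over $\Q(t)$. We next compute $C_h$ by counting walks. For a subgroup $N$ of $F$, let $W_N(w)$ be the series whose $n$th coefficient is the number of words of length $n$ in the letters, reduced or not, that represent elements of $N$.

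\begin{lemma}[Grigorchuk \cite{Gr}]\label{lem:cogrowth}
$\displaystyle\sum_{x\in N}t^{|x|}=\frac{1-t^2}{1+3t^2}\,W_N\Bigl(\frac t{1+3t^2}\Bigr)$.
\end{lemma}

\begin{proof}
Let $X_n\in\Z[F]$ be the sum of the elements of length $n$. Then $X_1^2=X_2+4$, and $X_1X_n=X_{n+1}+3X_{n-1}$ for $n\ge2$. So $(1+3t^2-tX_1)\sum X_nt^n=1-t^2$. Solve for $\sum X_nt^n$ by a geometric series, and add up the coefficients of the elements of $N$.
\end{proof}

\begin{definition}
$\alpha,\beta:F\to\Z$ are the homomorphisms with $\alpha(a)=\alpha(b)=\beta(a)=1$ and $\beta(b)=-1$. $\theta(w)=\sum\binom{2n}{n}^2w^{2n}$ is the Hadamard square of $\sum\binom{2n}{n}w^{2n}=(1-4w^2)^{-1/2}$.
\end{definition}

\begin{theorem}\label{thm:C}
Put $w=t/(1+3t^2)$.
\begin{enumerate}
\item[(a)] If $h=(0,0,0)$, then $C_h=2\sigma$.
\item[(b)] If $h=(\alpha,0,0)$, then $C_h=\sigma+\sqrt{(1-t^2)/(1-9t^2)}$.
\item[(c)] If $h=(\alpha,\beta,0)$, then
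\[
C_h=\frac{1-t^2}{1+3t^2}\left(\frac2{\sqrt{1-16w^2}}+\frac1{\sqrt{1-4w}}-\theta(w)\right).
\]
\end{enumerate}
\end{theorem}

\begin{proof}
Part (a) is clear. The map $(\alpha,\beta)$ is a bijection from the letters to $\{\pm1\}^2$. So a word of length $n$ is the same thing as a pair of sequences of $n$ signs. It lies in $\ker\alpha$ when the first sequence sums to $0$, and in $\ker\beta$ when the second does. Therefore
\[
W_{\ker\alpha}=W_{\ker\beta}=(1-16w^2)^{-1/2},\qquad W_{\ker\alpha\cap\ker\beta}=\theta(w).
\]
A word lies in $\ker(\alpha-\beta)$ when the exponent sum of $b$ is $0$. The number of such words of length $n$ is the constant term of $(2+y+y^{-1})^n$, which is $\binom{2n}{n}$. So $W_{\ker(\alpha-\beta)}=(1-4w)^{-1/2}$.

In (b), $3-v$ is $1$ plus the characteristic function of $\ker\alpha$. Apply Lemma \ref{lem:cogrowth}, noting that $(1+3t^2)^2-16t^2=(1-t^2)(1-9t^2)$.

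In (c), $3-v$ is the sum of the characteristic functions of $\ker\alpha$, $\ker\beta$ and $\ker(\alpha-\beta)$, minus that of $\ker\alpha\cap\ker\beta$. Indeed both sides are $0$, $1$ or $2$ according as $v$ is $3$, $2$ or $1$. Apply Lemma \ref{lem:cogrowth} to each term.
\end{proof}

Theorems \ref{thm:formula} and \ref{thm:C} give:

\begin{corollary}\label{cor:alg}
The growth series of $A*F_4$ is rational with respect to $S_{(0,0,0)}$. With respect to $S_{(\alpha,0,0)}$ it is algebraic of degree $2$ over $\Q(t)$.
\end{corollary}

\section{Transcendence results (growth rates)}

For $0<\kappa<1$ let $K(\kappa)$ and $E(\kappa)$ be the complete elliptic integrals of the first and second kinds with modulus $\kappa$. The following facts are classical; see \cite[Chapters 20--22]{WW}.

\begin{lemma}\label{lem:classical}
\leavevmode
\begin{enumerate}
\item[(a)] $\theta(w)=\frac2\pi K(4w)$ for $0<w<\frac14$.
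\item[(b)] $\kappa(1-\kappa^2)\,\dfrac{dK}{d\kappa}=E-(1-\kappa^2)K$.
\item[(c)] Let $\wp$ be the Weierstrass function whose cubic has roots
\[
e_1=\tfrac13(2-\kappa^2),\qquad e_2=\tfrac13(2\kappa^2-1),\qquad e_3=-\tfrac13(1+\kappa^2).
\]
Its invariants lie in $\Q[\kappa]$. The number $2K$ is a period of $\wp$, and the corresponding quasi-period is $2E-2e_1K$.
\end{enumerate}
\end{lemma}

\begin{theorem}[Schneider \cite{Sc}]\label{thm:schneider}
If $\Omega\ne0$ is a period of a Weierstrass function with algebraic invariants, then $\Omega/\pi$ is transcendental.
\end{theorem}

From this and Lemma \ref{lem:classical} we get the fact that \cite{Mo} uses at a rational point:

\begin{corollary}\label{cor:theta}
$\theta(w)$ is transcendental for each algebraic $w$ in $(0,\frac14)$.
\end{corollary}

In \cite{Mo} the point of evaluation is given and the value is shown to be transcendental. For us it is the point that is unknown, and we argue that it cannot be algebraic. Bell, Diller and Jonsson \cite{BDJ} treat a dynamical degree in this way, with a different series.

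\begin{theorem}\label{thm:main}
The growth rate of $A*F_4$ with respect to $S_{(\alpha,\beta,0)}$ is transcendental.
\end{theorem}

\begin{proof}
Let $h=(\alpha,\beta,0)$ and $r=1/\omega_h$. There are $12$ switches, and at most $3$ have any given first index. So there are at least $9^n$ reduced products of $n$ switches. By the proof of Lemma \ref{lem:matrix} they are distinct elements of length $n$. Hence $0<r\le\frac19$.

The coefficients of $C_h$ lie between $0$ and those of $2\sigma$. So $C_h$ converges for $|t|<\frac13$, and $t^2C_h(t)<1$ on $[0,\frac19]$. The arrow $[4,g,4]$ has length $D(g)$, so the coefficients of $B$ are at most those of $f_h$. Thus $B$ converges on $[0,r)$, where it is at least $1$. The rational function $1/B$ is therefore bounded on $[0,r)$, and has no pole at $r$.

It follows that (\ref{eq:f}) holds numerically on $[0,r)$, and that its right-hand side is continuous on $[0,r]$. The left-hand side tends to $0$ as $t$ increases to $r$. So
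\[
\frac{(1-r)(1-2r)^2}{(1+r)(1-r^2C_h(r))}=4-\frac1B(r)-\frac{3(1-r)(1-3r)}{(1+r)^2}.
\]

Suppose that $r$ is algebraic. Then the right-hand side of this equation is algebraic. The numerator on the left is algebraic and non-zero, so $C_h(r)$ is algebraic. When $|t|\le\frac19$ we have $|t/(1+3t^2)|<\frac14$, so Theorem \ref{thm:C}(c) holds numerically at $t=r$. It shows that $\theta$ takes an algebraic value at the algebraic point $r/(1+3r^2)$ of $(0,\frac14)$. This contradicts Corollary \ref{cor:theta}.
\end{proof}

Recall that a power series is D-finite if it satisfies a non-trivial linear differential equation with polynomial coefficients. Algebraic series are D-finite.

\begin{corollary}\label{cor:dfinite}
$f_{(\alpha,\beta,0)}$ is not D-finite.
\end{corollary}

\begin{proof}
A D-finite series in $\Q[[t]]$ satisfies an equation with coefficients in $\Q[t]$. Its singularities are zeros of the leading coefficient, and so are algebraic. But by Pringsheim's theorem the transcendental number $1/\omega_h$ is a singularity of $f_h$.
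\end{proof}

In the basic example $\Gamma$ is $(F_2\times\Z)*F_4$, and the growth rate of Theorem \ref{thm:main} is about $33.3$. This is a right-angled Artin group, so it is biautomatic and acts geometrically on a CAT(0) cube complex \cite{NR}. It is also the fundamental group of a compact $3$-manifold: the boundary connected sum of a handlebody of genus $4$ with the product of a one-holed torus and a circle.

For a one-ended example take $\Gamma\times\Z$, with $S_h$ and the two generators of $\Z$. This multiplies the growth series by $(1+t)/(1-t)$ and leaves the growth rate unchanged.

\section{Transcendence results (spectral radii)}

We turn to a second invariant, for which the standard generators suffice. Given a group with generating set $S$, let $W(w)$ be the series whose $n$th coefficient is the number of words of length $n$ that represent $1$. If $W$ has radius of convergence $r$, the spectral radius of simple random walk is $\rho=1/(r|S|)$.

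For virtually free groups $W$ is algebraic \cite{Wo1}, and so $\rho$ is algebraic. Kassabov and Pak \cite{KP} showed that $\rho$ takes continuum many values on finitely generated groups, and Bodart's group \cite{Bo} is finitely presented. We know of no earlier transcendental example that is finitely presented and has solvable word problem. Sarnak has asked about surface groups; our method does not reach these.

Put $y=wW(w)$, solve for $w$ as a power series in $y$, and set $R(y)=\frac1w-\frac1y$. We use the theorem that $R$ is additive for free products, the generating set being the union of those of the factors; see \cite{Vo} or \cite[Section 9]{Wo2}. For $\Z$ we have $W=(1-4w^2)^{-1/2}$, so that $R$ is
\[
\varphi(y)=\frac{\sqrt{1+4y^2}-1}{y}.
\]
For $\Z^2$ we have $W=\theta$, since $\ker\alpha\cap\ker\beta$ is the commutator subgroup of $F$.

Now fix $m\ge1$, and let $W$, $r$ and $\rho$ be those of $\Z^2*F_m$ with its $2m+4$ standard generators. For $0<\xi<\frac14$ put
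\[
y(\xi)=\xi\,\theta(\xi),\qquad \lambda(\xi)=\frac1\xi+m\,\varphi(y(\xi)),\qquad w(\xi)=\frac1{\lambda(\xi)}.
\]
The function $w(\xi)$ is real-analytic on $[0,\frac14)$, with $w(0)=0$ and $w'(0)=1$. Additivity of $R$ says that for small $\xi$,
\begin{equation}\label{eq:free}
w(\xi)\,W(w(\xi))=y(\xi).
\end{equation}
The next lemma is a case of the analysis in \cite[Section 9]{Wo2}; we include the short proof.

\begin{lemma}\label{lem:critical}
There is a $\xi_0$ in $(0,\frac14)$ with $\lambda'(\xi_0)=0$ and $\lambda(\xi_0)=1/r$.
\end{lemma}

\begin{proof}
We have
\[
\lambda'=-\frac1{\xi^2}+m\,\varphi'(y)\,y',\qquad \varphi'(y)=\frac{1-(1+4y^2)^{-1/2}}{y^2}.
\]
Since $\binom{2n}{n}^2/16^n\sim1/(\pi n)$, $y$ tends to infinity like a constant multiple of $-\log(\frac14-\xi)$ as $\xi\to\frac14$. Suppose $\lambda'$ were negative throughout $(0,\frac14)$. Then $y'/y^2$ would be bounded near $\frac14$. Integrating, we would get $1/y=O(\frac14-\xi)$, which is false. As $\lambda'$ is negative near $0$, it has a least zero $\xi_0$ in $(0,\frac14)$.

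Let $w_0=w(\xi_0)$. Since $w'>0$ on $[0,\xi_0)$, the function $w(\xi)$ has a real-analytic inverse on $[0,w_0)$. So (\ref{eq:free}) continues $W$ analytically along $[0,w_0)$, and Pringsheim's theorem gives $r\ge w_0$. If $r>w_0$, then (\ref{eq:free}) holds in a neighborhood of $\xi_0$. Differentiating it there gives $y'(\xi_0)=0$, which is impossible since $y'\ge1$. So $r=w_0$.
\end{proof}

Schneider's theorem is not enough here, since $\xi_0$ may be transcendental whether or not $r$ is. But Lemma \ref{lem:critical} gives two equations, and we can use the following result from \cite[Chapter 7]{Chu}. It is also a consequence of Nesterenko's theorem \cite{Ne}.

\begin{theorem}[Chudnovsky]\label{thm:chud}
Let $\wp$ be any Weierstrass function, with invariants $g_2,g_3\in\mathbb C$. Let $\Omega\ne0$ be a period, with quasi-period $\eta$. Then at least two of $g_2$, $g_3$, $\Omega/\pi$, $\eta/\pi$ are algebraically independent over $\Q$.
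\end{theorem}

\begin{corollary}\label{cor:two}
For every real $\xi$ in $(0,\frac14)$, the field $\Q(\xi,\theta(\xi),\theta'(\xi))$ has transcendence degree at least $2$.
\end{corollary}

\begin{proof}
Take $\kappa=4\xi$. By Lemma \ref{lem:classical}(a) and (b), the field contains $\kappa$, $K/\pi$ and $E/\pi$. By (c), it contains the four numbers of Theorem \ref{thm:chud} for $\Omega=2K$.
\end{proof}

\begin{theorem}\label{thm:rho}
For every $m\ge1$, simple random walk on $\Z^2*F_m$, with the standard generators, has transcendental spectral radius.
\end{theorem}

\begin{proof}
Suppose that $\rho$, and hence $r$, is algebraic. Let $\xi_0$ be as in Lemma \ref{lem:critical}, let $y_0=y(\xi_0)$, and let $L$ be the algebraic closure of $\Q(\xi_0)$ in $\mathbb C$.

The equation $\lambda(\xi_0)=1/r$ shows that $\varphi(y_0)\in L$. For $y>0$ we have $0<\varphi(y)<2$ and $y=2\varphi(y)/(4-\varphi(y)^2)$. So $y_0\in L$, and $\varphi'(y_0)$ is a non-zero element of $L$. The equation $\lambda'(\xi_0)=0$ now shows that $y'(\xi_0)\in L$.

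Since $y=\xi\theta$, both $\theta(\xi_0)$ and $\theta'(\xi_0)$ lie in $L$. But $L$ has transcendence degree at most $1$, contradicting Corollary \ref{cor:two}.
\end{proof}

When $m=1$ the group is $\langle a,b,c\mid ab=ba\rangle$, and $\rho$ is about $0.812$. The proof of Corollary \ref{cor:dfinite} shows that its series $W$ is not D-finite. The first such example among linear groups, due to Garrabrant and Pak \cite{GP}, lies in $SL_4(\Z)$.

Thus the growth rate and the spectral radius can each be transcendental for a right-angled Artin group, and the one group $(F_2\times\Z)*F_4$ has rational, irrational algebraic and transcendental growth series.

\end{document}
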